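\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mcl}{\mathcal}
\newcommand{\msf}{\mathsf}
\newcommand{\ov}{\overline}
\newcommand{\un}{\mathfrak{u}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}

\title[Slow cooling of spherical spin glasses]{Slow cooling of spherical spin glasses with full replica symmetry breaking}
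\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Langevin dynamics on spherical mixed $p$-spin models with full replica symmetry breaking, cooled at a small rate that does not depend on the dimension. We show that the dynamics keeps the equilibrium free energy throughout the spin glass phase. In particular, simulated annealing reaches the ground state energy, to any precision, in a time of order one. We also express the violation of the fluctuation-dissipation theorem in terms of the Parisi measure, and prove for even mixtures that the states visited are arranged ultrametrically.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article describes the off-equilibrium regime that a mean-field spin glass with a continuous hierarchy of states reaches when it is slowly cooled.

The spherical mixed $p$-spin model is the centred Gaussian field $H$ on the sphere of radius $\sqrt N$ in $\R^N$ with covariance
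$$
\E[H(x)H(x')]=N\xi(x\cdot x'/N),\qquad \xi(q)=\sum_{p\ge2}\gamma_p^2q^p .
$$
It has \emph{full replica symmetry breaking} when $\psi=(\xi'')^{-1/2}$ is concave on $[0,1]$. For a model of this class that is not purely quadratic, and at inverse temperature $\beta>\psi(0)$, the support of the Parisi measure is a whole interval $[0,q_\beta]$. We run Langevin dynamics from a uniform point, and let $N$ tend to infinity before any other limit is taken.

On such time scales, the system cannot cross extensive barriers. Cugliandolo and Kurchan \cite{CK}, and Franz and M\'ezard \cite{FM}, nevertheless predicted that for models with a continuous hierarchy, the aging regime reproduces the Parisi solution in three ways. The energy and the plateau of the correlation function approach their equilibrium values. The fluctuation-dissipation theorem fails, and the ratio measuring this failure is the distribution function of the Parisi measure. Finally, the correlations between three distant times are ultrametric. Franz, M\'ezard, Parisi and Peliti \cite{FMPP} argued that the second prediction should follow from a robust form of the first. This is the basis of the proposal to measure the Parisi order parameter by response experiments. The predictions were made for a sudden quench, under the postulate that the system forgets any finite part of its history. Simulations have since cast doubt on this postulate \cite{Be,FFR,FZ}.

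Most rigorous work on aging concerns a different mechanism, in which the system hops between deep traps on exponential time scales. For the random energy model, Mathieu and Mourrat \cite{MM} treated dynamics whose jumps feel the energy landscape, and the Metropolis dynamics was then handled in \cite{CW,Ga}; see \cite{BBC} for random hopping on $p$-spin models. On time scales of order one, the spherical model with $p=2$ was solved by diagonalization \cite{BDG1}. For general mixtures, the limiting equations were derived in \cite{BDG2} and analysed at high temperature in \cite{DGM}. At low temperature, one has bounds on the energy \cite{BGJ}, the limiting energy of pure models as $\beta\to\infty$ \cite{Se}, and the fact that stable wells are not reached \cite{HS2}. Annealed Langevin dynamics samples the Gibbs measure in part of the replica symmetric phase \cite{HMRW}. Under full replica symmetry breaking, Subag \cite{Su1} reached the ground state energy with an algorithm designed for that purpose. To our knowledge, none of the three predictions had been proved for Langevin dynamics in a phase with full replica symmetry breaking.

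We prove them for slow cooling. Let the inverse temperature $\beta(t)$ increase from $0$ at speed at most $\eta$; it may be held constant for arbitrarily long. The following statements hold uniformly in $t$, when $N\to\infty$ and then $\eta\to0$.
\begin{itemize}
\item The relative entropy per spin of the law of the dynamics with respect to the Gibbs measure vanishes, and the energy and the plateau take their equilibrium values (Theorem~\ref{t:free} and Proposition~\ref{p:plateau}). Hence simulated annealing reaches the ground state energy $\int_0^1\sqrt{\xi''}$, up to any given error, in a time independent of $N$.
\item The generalized susceptibilities of \cite{CK}, of every order present in $\xi$, are given by the moments of the Parisi measure (Theorem~\ref{t:response}).
\item If $\xi$ is even and not purely quadratic, then the local time averages of the configuration form an ultrametric set, up to sign (Theorem~\ref{t:ultra}).
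\end{itemize}

\medskip

Here is an outline of the proof. By the second law of thermodynamics, the deficit of free energy is at most the integral in $\beta$ of the deficit of energy. Gronwall's lemma would conclude if the energy deficit were bounded by a constant times the free energy deficit. For a general probability measure, it is only bounded by the square root, and this is useless. The heart of the paper is that the linear bound holds as soon as the dynamics produces little entropy.

When this is the case, the dynamics fluctuates around an approximate solution $m$ of the TAP (Thouless--Anderson--Palmer) equation. The danger is that it might compensate for a poor value of $H(m)$ by spreading over exponentially many such solutions. We count them as follows. Around each $m$, we build a second cloud of configurations, which is \emph{hotter} than the physical one and lives on a \emph{larger} sphere. The two changes are tuned so that the TAP equation is unaffected. We show that $m$ can then be recovered from a single point of its hot cloud. The hot clouds are thus essentially disjoint, and their number is bounded through the partition function of the larger sphere. The entropy gained by giving up one unit of energy is then at most the inverse temperature of the hot clouds. This is smaller than $\beta$, and the linear bound follows.

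Several tools come from earlier work. The control of the fluctuation-dissipation relation by entropy production is due to \cite{CDK}; see also \cite{LMRRW}. We use Gaussian conditioning as in \cite{Bo}, the planting argument of \cite{AC}, and Subag's idea \cite{Su2} of studying a band through many orthogonal replicas. The counting bound has the form of the Legendre transform proposed in \cite{Mo}. The proof of ultrametricity analyses the case of equality in the algorithmic upper bound of Huang and Sellke \cite{HS1}.

\medskip

Some neighbouring questions remain open. We do not treat a sudden quench, which creates a free energy deficit of order one at the start; our argument bounds the growth of the deficit, and does not show that it decays. We do not show that the system eventually decorrelates from every past configuration. Our count of states relies on the fact that, in spherical models, $\beta$ times the distribution function of the Parisi measure does not depend on $\beta$ below $q_\beta$. We therefore make no claim about Ising spins.

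\medskip

Section~\ref{s:defs} sets up the notation. Section~\ref{s:cond} isolates the part of the disorder that the dynamics has not yet explored. Sections~\ref{s:local} and~\ref{s:tap} describe the dynamics in a time window with small entropy production. Section~\ref{s:high} contains a relaxation result for the hot clouds, which are used in Section~\ref{s:count} to count the states. The three main theorems are stated and proved in Sections~\ref{s:free}, \ref{s:response} and~\ref{s:ultra}.

\section{Definitions and notations}
\label{s:defs}

For $x,x'\in\R^N$, we write $\la x,x'\ra=x\cdot x'/N$ and $\|x\|^2=\la x,x\ra$. We denote by $|x|$ the Euclidean norm, by $\nabla$ the Euclidean gradient, and by $\un$ the uniform probability measure on $S_N=\{\|x\|=1\}$. A \emph{mixture} is a series $\xi$ as above with radius of convergence larger than $1$. We fix $Q_0>1$ smaller than this radius. Given independent standard Gaussians $(g_{i_1\dots i_p})$, let
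$$
H_p(x)=\gamma_pN^{-\frac{p-1}2}\sum g_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad H=\sum_pH_p,\qquad h=H/N .
$$
By \cite[Corollary~59]{BSZ}, outside an event of exponentially small probability,
\begin{equation}
\label{e:reg}
\|\nabla^2H(x)\|_\op\le K,\qquad \|\nabla^2H(x)-\nabla^2H(x')\|_\op\le K\|x-x'\|
\end{equation}
whenever $\|x\|^2,\|x'\|^2\le Q_0$. In particular, $\|\nabla H(x)\|\le K\|x\|$. The exceptional event contributes $o(1)$ to the expectations that we estimate, and we ignore it.

We assume that
\begin{equation}
\label{e:frsb}
\gamma_2\ne0\quad\text{and}\quad\psi=(\xi'')^{-1/2}\text{ is concave on }[0,1].
\end{equation}
Examples are $\xi(q)=q^2+\gamma^2q^4$ with $\gamma^2\le1/12$, $\xi(q)=\cosh q-1$, and $\xi''(q)=2+e^q$. Concavity is not used in Sections~\ref{s:cond} to~\ref{s:count}. We set
\begin{gather*}
\xi_q(x)=\xi(q+x)-\xi(q)-\xi'(q)x,\qquad \msf g(q)=\int_0^q\sqrt{\xi''},\\
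\Theta(\beta,Q,q)=\tfrac12\log(Q-q)+\tfrac{\beta^2}2\,\xi_q(Q-q).
\end{gather*}

For $Q\le Q_0$, let
$$
F(\beta,Q)=\frac12\log Q+\lim_{N\to\infty}\frac1N\,\E\log\int e^{\beta H(\sqrt Qx)}\,\d\un(x),\qquad F(\beta)=F(\beta,1).
$$
The Crisanti--Sommers formula \cite{CS}, proved in \cite{Ta,Ch}, states that for every mixture, with $\ell(x)=\beta(Q-x)$,
\begin{equation}
\label{e:CS}
F(\beta,Q)=\frac12\log Q+\inf_\varphi\ \frac\beta2\int_0^Q\Big(\xi''\varphi+\frac1\varphi-\frac1\ell\Big).
\end{equation}
The infimum is over concave non-increasing $\varphi$ that coincide with $\ell$ near $Q$. (The usual order parameter is the measure $\mu$ with $\beta\mu([0,x])=-\varphi'(x+)$.) Since $\varphi\le\ell$, pointwise minimization shows that \emph{$\psi\wedge\ell$ is optimal whenever it is concave}. If in addition $\ell\le\psi$ on $[q,Q]$, then
\begin{equation}
\label{e:Fq}
F(\beta,Q)=\Theta(\beta,Q,q)+\beta\msf g(q)+\beta\int_0^q\frac{(\psi-\ell)_+^2}{2\ell\psi^2}.
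\end{equation}
Under \eqref{e:frsb} and for $Q=1$, the optimizer is $\varphi_\beta(x)=\psi(x)\wedge\beta(1-x)$. We write $\mu_\beta$ for the corresponding Parisi measure, and $q_\beta$ for the smallest $q\ge0$ with $\beta(1-q)\le\psi(q)$. Differentiating \eqref{e:Fq} gives the equilibrium energy
$$
\msf E(\beta):=F'(\beta)=\int_0^1\xi''\varphi_\beta=\msf g(q_\beta)+\beta\xi_{q_\beta}(1-q_\beta).
$$
Its limit $\msf g(1)$ as $\beta\to\infty$ is the ground state energy $\lim_N\E\max_{S_N}h$.

We fix $\ov\beta<\infty$. For $\eta\le1$, an \emph{$\eta$-slow schedule} is a non-decreasing $\eta$-Lipschitz function $\beta:\R_+\to[0,\ov\beta]$ with $\beta(0)=0$. The dynamics $(\sigma_t)$ starts from $\un$, independently of $H$. Its generator is $\mcl L_t=\Delta_S+\beta(t)\nabla_SH\cdot\nabla_S$, where $\Delta_S$ and $\nabla_S$ are the Laplacian and the gradient on $S_N$. In terms of a standard Brownian motion $B$ in $\R^N$,
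\begin{equation}
\label{e:sde}
\d\sigma_t=\big(\beta(t)\nabla H(\sigma_t)-z_t\sigma_t\big)\d t+\sqrt2\,\d B_t+\sigma_t\Big(\frac{\d t}N-\sqrt2\la\sigma_t,\d B_t\ra\Big),
\end{equation}
where $z_t=1+\beta(t)\la\sigma_t,\nabla H(\sigma_t)\ra$. We write $\mcl F_t$ for the $\sigma$-algebra generated by $H$, the initial configuration, and $B$ up to time $t$.

\medskip

\noindent\textbf{General notations.} The symbols $\P$ and $\E$ refer to all the randomness. Relative entropy is written $\KL(\cdot\,|\,\cdot)$, and $\D f$ is the Jacobian of $f$. The constant $K$ may change from line to line. Unless otherwise stated, it depends only on $\xi$ and $\ov\beta$.

\section{The unexplored disorder}
\label{s:cond}

Up to a small error, the dynamics only evaluates $\nabla H$ at a bounded number of points. In this section, we use this to extract a part of $H$ that is independent of the past, and we compute how the future correlates with it.

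Write $b_t(x)=\beta(t)\nabla H(\hat x)-(1+\beta(t)\la\hat x,\nabla H(\hat x)\ra)\hat x$, where $\hat x$ is the projection of $x$ on the ball $\{\|x\|^2\le Q_0\}$. The \emph{Euler scheme} of mesh $\delta$ starts from the initial configuration and is defined by $x_{j+1}=x_j+\delta b_{j\delta}(x_j)+\sqrt2(B_{(j+1)\delta}-B_{j\delta})$.

\begin{lem}
\label{l:euler}
Fix $T,\eps>0$. For $\delta$ small enough, the following hold outside an event of probability exponentially small in $N$.
\begin{enumerate}
\item For all $t\le T$, we have $\|\sigma_t-x_{\lfloor t/\delta\rfloor}\|\le\eps$.
\item For given $s,t\le T$, each of $h(\sigma_t)$, $z_t$, $\la\sigma_t,\sigma_s\ra$ and $\la\sigma_t,B_s\ra$ is within $\eps$ of its mean.
\end{enumerate}
This remains true if a bounded multiple of $N\xi(\la\cdot,\sigma_0\ra)$ is added to $H$.
\end{lem}

\begin{proof}
The martingale in the last term of \eqref{e:sde} has quadratic variation $2T/N$ for the norm $\|\cdot\|$. It therefore exceeds a given level with exponentially small probability. The drift $b_t$ is bounded and Lipschitz by \eqref{e:reg}, so Gronwall's lemma gives (1).

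Represent the initial configuration as a normalized Gaussian vector. Changing the couplings from $g$ to $g'$ changes $\nabla H(x)$ by at most $K|g-g'|/\sqrt N$ in the norm $\|\cdot\|$. Hence the analogues for the Euler scheme of the quantities in (2) are $O(N^{-1/2})$-Lipschitz functions of the underlying Gaussians, on a set whose complement is exponentially unlikely. We extend them to globally Lipschitz functions, and (2) follows from Gaussian concentration and (1). The additional term in $H$ satisfies the same bounds.
\end{proof}

The same use of Gronwall's lemma shows that on a bounded time interval, the dynamics depends continuously on its starting point and on the schedule, uniformly in $N$.

Let $\mcl V$ be a subspace of $\R^N$, and $\Pi$ the orthogonal projection on it. For $v\in\mcl V$ and $u\in\mcl V^\perp$, we define $G$ by
\begin{equation}
\label{e:G}
H(v+u)=H(v)+\nabla H(v)\cdot u+G(v+u).
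\end{equation}
In a basis adapted to $\mcl V$, the field $G$ collects the monomials of degree at least $2$ in $u$. For deterministic $\mcl V$, it is thus independent of $H-G$, and
\begin{equation}
\label{e:covG}
N^{-1}\E[G(v+u)G(v'+u')]=\xi_{\la v,v'\ra}(\la u,u'\ra).
\end{equation}

\begin{lem}
\label{l:fresh}
Let $y_1,\dots,y_k$ be points such that each $y_i$ is a function of $(\nabla H(y_j))_{j<i}$ and of a random variable $U$ independent of $H$. Let $\mcl V$ be the span of the $y_i$ and the $\nabla H(y_i)$. Conditionally on $U$, on these vectors and on $H-G$, the field $G$ is centred Gaussian with covariance \eqref{e:covG}.
\end{lem}

\begin{proof}
By induction on $k$, the conditional law of $H$ given $U$ and the $\nabla H(y_i)$ is obtained by treating the $y_i$ as deterministic. The linear constraints so imposed involve only $H-G$, because $\nabla G$ vanishes on $\mcl V$.
\end{proof}

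Assume now that $\mcl V$ has bounded dimension and is given, together with $H-G$. We run the dynamics on $[a,T]$ from a given point, with $G$ as in Lemma~\ref{l:fresh}. For a partition $(s_j)$ of $[a,T]$, let
\begin{equation}
\label{e:hatG}
\widehat G(x)=\sum_j\beta(s_j)\big[\xi'(\la x,\sigma_{s_j}\ra)-\xi'(\la\Pi x,\sigma_{s_j}\ra)\big]\,\frac{\la x,B_{s_{j+1}}-B_{s_j}\ra}{\sqrt2}.
\end{equation}

\begin{prop}
\label{p:response}
Let $x$ and $e$ be functions of the path $(\sigma_s)_{a\le s\le T}$, with $\|x\|,\|e\|\le1$. If the partition has mesh $\delta$, then
$$
\limsup_{N\to\infty}\E\Big[\big|N^{-1}G(x)-\widehat G(x)\big|^2+\big|\la\nabla G(x),e\ra-\partial_e\widehat G(x)\big|^2\Big]\le K(T-a)\delta .
$$
The same holds for each homogeneous component of $G$ and $\widehat G$. If $G$ has a non-zero mean, it holds for $G$ minus its mean.
\end{prop}

\begin{proof}
Write $G(x)=g\cdot\Phi(x)$, where $g$ is a sequence of independent standard Gaussians and $\Phi$ takes values in $\ell^2$. On the unit ball, $|\Phi|^2\le KN$ and $\|\D\Phi\|_\op\le K$. Moreover, the squared Hilbert--Schmidt norm of $\D\Phi(x)$ is at most $KN$, and that of $\D\Phi(x)-\D\Phi(x')$ is at most $KN\|x-x'\|^2$. Let $\D_S\Phi$ be the Jacobian along the sphere. By Girsanov's theorem, the likelihood of the path has the form $\exp(g\cdot b-g\cdot Ag/2)$, where $b$ and $A$ are functions of the path and
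$$
A=\frac12\int_a^T\beta(s)^2\,\D_S\Phi\,\D_S\Phi^{\msf T}(\sigma_s)\,\d s,\qquad Z:=b-Ag=\frac1{\sqrt2}\int_a^T\beta(s)\,\D_S\Phi(\sigma_s)\,\d B_s .
$$
Given the path, $g$ is thus Gaussian with mean $(I+A)^{-1}b$ and covariance $(I+A)^{-1}$. Hence $g-Z=(I+A)g-b$ is centred with covariance $I+A$, and $\|A\|_\op$ is bounded. It follows that $l\cdot(g-Z)\to0$ in $L^2$ for every function $l$ of the path with $|l|^2\le K/N$. We take for $l$ the vector $\Phi(x)/N$ or $\partial_e\Phi(x)/N$, or one of their homogeneous components.

It remains to compute $l\cdot Z$. Freezing the integrand of $Z$ on each interval of the partition makes an error of mean square at most $KN(T-a)\delta$. Replacing $\D_S\Phi$ by $\D\Phi\,(1-\Pi)$ makes an error of bounded mean square, since the difference has bounded rank. After these changes, \eqref{e:covG} shows that $\Phi(x)\cdot Z/N$ is given by \eqref{e:hatG} with $B$ replaced by $(1-\Pi)B$. Finally, the increments of $\Pi B$ have norm $O(N^{-1/2})$.
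\end{proof}

\section{Local equilibrium}
\label{s:local}

Let $\rho_t$ be the density with respect to $\un$ of the law of $\sigma_t$ given $H$. We define the energy, the free energy and the entropy production of the dynamics by
\begin{gather*}
E_N(t)=\E[h(\sigma_t)],\qquad f_N(t)=\beta(t)E_N(t)-N^{-1}\E[\log\rho_t(\sigma_t)],\\
I_N(t)=\E\big\|\nabla_S(\log\rho_t-\beta(t)H)(\sigma_t)\big\|^2 .
\end{gather*}
The Fokker--Planck equation and an integration by parts give
\begin{equation}
\label{e:second}
F(\beta(t))-f_N(t)=\int_0^t\big(\msf E(\beta(s))-E_N(s)\big)\,\d\beta(s)-\int_0^tI_N(s)\,\d s .
\end{equation}
Up to $o(1)$, the left-hand side is $N^{-1}$ times the expected relative entropy of $\rho_t$ with respect to the Gibbs measure. In particular, it is asymptotically non-negative, and the total entropy production is at most $K$.

A \emph{quiet sequence} consists of $\eta_n$-slow schedules $\beta_n$ with $\eta_n\to0$, times $t_n$ with $\beta_n(t_n)\to\beta>0$, and for each $n$ an infinite set of values of $N$, along which
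$$
\lim_{n\to\infty}\limsup_{N\to\infty}\int_{t_n-L}^{t_n+L}I_N=0\qquad\text{for every }L .
$$
Until the end of Section~\ref{s:count}, we fix a quiet sequence and \emph{count time from $t_n$}. We extract subsequences in $N$ and $n$ as needed, and denote by $f$ the iterated limit of $f_N(0)$. For random quantities that may depend on a parameter $L$, we write $X\approx Y$ if
$$
\lim_{L\to\infty}\limsup_{n\to\infty}\limsup_{N\to\infty}\E\big[\|X-Y\|\wedge1\big]=0 .
$$

\begin{prop}
\label{p:local}
There exist constants $E$ and $z\le K$, and a continuous, convex, non-increasing function $C:\R_+\to[0,1]$ with $C(0)=1$ and $C'(0+)=-1$, such that for all fixed $s\le t$,
$$
h(\sigma_t)\approx E,\qquad z_t\approx z,\qquad\la\sigma_t,\sigma_s\ra\approx C(t-s),
$$
\begin{equation}
\label{e:fdt}
\frac{\la\sigma_t,B_t-B_s\ra}{\sqrt2}\approx1-C(t-s),\qquad\E\big\|\E[\sigma_t\,|\,\mcl F_s]\big\|^2\approx C(2(t-s)).
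\end{equation}
\end{prop}

\begin{proof}
Let $\msf x$ be the identity map of $S_N$, let $P_{s,t}$ be the transition operator of the dynamics, and let $P_u$ be the semigroup at the frozen inverse temperature $\beta_n(t_n)$. By \eqref{e:reg} and the Bakry--\'Emery gradient bound \cite{BGL}, the Jacobians of $P_{s,t}\msf x$ and $P_{t-s}\msf x$ have operator norm at most $e^{K(t-s)}$. By the remark following Lemma~\ref{l:euler}, $P_{s,t}\msf x(\sigma_s)\approx P_{t-s}\msf x(\sigma_s)$.

Let $\phi_1,\phi_2:S_N\to\R^N$ be bounded and have bounded Jacobians, and let $\phi:S_N\to\R$ satisfy $|\nabla_S\phi|=O(N^{-1/2})$. All of these may depend on $H$. Integrating by parts against $\rho_s$, we get
\begin{align}
\E[\mcl L_s\phi(\sigma_s)]&=O\big(I_N(s)^{1/2}\big),\label{e:ibp1}\\
\E[\la\phi_1,\mcl L_s\phi_2\ra(\sigma_s)]&=-N^{-1}\E[\tr(\D\phi_1^{\msf T}\D\phi_2)(\sigma_s)]+O\big(I_N(s)^{1/2}\big).\label{e:ibp2}
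\end{align}
By \eqref{e:ibp1}, the expectations of $h$, $\la\msf x,\nabla H\ra$ and $\la P_u\msf x,P_v\msf x\ra$ at $\sigma_s$ are asymptotically independent of $s$. The main term in \eqref{e:ibp2} is symmetric in $\phi_1$ and $\phi_2$. Hence $(\partial_u-\partial_v)\E\la P_u\msf x,P_v\msf x\ra(\sigma_s)$, averaged over $s\in[0,1]$, tends to $0$. Along a subsequence, we thus have
$$
\E[\la P_u\msf x,P_v\msf x\ra(\sigma_s)]\approx C(u+v)
$$
for some function $C$, which is Lipschitz since the drift is bounded. It satisfies $C\ge0$ and $2C(u+v)\le C(2u)+C(2v)$. It is therefore convex, and non-increasing since it is bounded. The identity $\la x,b_t(x)\ra=-1$ on $S_N$ gives $C'(0+)=-1$.

The martingale $s\mapsto P_{s,t}\msf x(\sigma_s)$ has differential $\sqrt2\,\D P_{s,t}\msf x\,\d B_s$, so that
\begin{equation}
\label{e:r}
\frac{\E\la\sigma_t,B_t-B_s\ra}{\sqrt2}=\int_s^tr_N(t,u)\,\d u,\qquad r_N(t,s):=\frac1N\E[\tr\D P_{s,t}\msf x(\sigma_s)].
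\end{equation}
On the other hand, by \eqref{e:ibp1} and \eqref{e:ibp2},
\begin{align*}
\partial_s\E\la\sigma_t,\sigma_s\ra&=\E\big[\mcl L_s\la\msf x,P_{s,t}\msf x\ra(\sigma_s)-\la\msf x,\mcl L_sP_{s,t}\msf x\ra(\sigma_s)\big]\\
&=r_N(t,s)+O\big(I_N(s)^{1/2}\big).
\end{align*}
We integrate in $s$, and conclude by part (2) of Lemma~\ref{l:euler}.
\end{proof}

\section{The landscape around the current state}
\label{s:tap}

We set $q=\lim_{t\to\infty}C(t)$ and $\chi=\beta(1-q)$. Our goal here is to show that the dynamics fluctuates around a solution of the TAP equation with squared norm $q$.

Let $a=-2L$. We run the Euler scheme from the initial time up to time $a$. Its mesh depends on $n$ and $L$, and is small enough for the error to be at most $1/n$. Let $m$ be the average of the scheme over $[-3L,-2L]$, rescaled so that $\|m\|^2=q$. By Proposition~\ref{p:local}, the rescaling is asymptotically negligible, and $\la m,\sigma_s\ra\approx q$ uniformly for $s\in[a,L]$. Let $\mcl V$ be spanned by the points of the scheme, by $m$, and by the gradients evaluated by the scheme together with $\nabla H(m)$. Its dimension is bounded in $N$, and Lemma~\ref{l:fresh} applies.

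For $t\in[-L,L]$, the three quantities $\E\|\E[\sigma_t|\mcl F_a]\|^2$, $\E\la\sigma_t,m\ra$ and $\|m\|^2$ are all $\approx q$. Hence $\E[\sigma_t|\mcl F_a]\approx m$. By the gradient bound, the variance of $\la\sigma_t,e\ra$ given $\mcl F_a$ is $O(\|e\|^2/N)$. Therefore, uniformly for $t\in[-L,L]$,
\begin{equation}
\label{e:center}
\Pi\sigma_t\approx m,\qquad\la\sigma_t-m,e\ra\approx0\quad\text{if $e$ is bounded and $\mcl F_a$-measurable.}
\end{equation}

\begin{thm}
\label{t:tap}
We have $1-q\ge1/K$ and $\chi\le\psi(q)$. Moreover,
\begin{align}
h(m)&\approx\msf h:=E-\beta\xi_q(1-q),\label{e:hm}\\
\nabla H(m)&\approx\big(\chi^{-1}+\chi\xi''(q)\big)m.\label{e:tap}
\end{align}
\end{thm}

\begin{proof}
In this proof, we restart the dynamics at time $a$ from the last point of the Euler scheme, normalized to lie on $S_N$. The effect on $[a,L]$ is negligible, and Proposition~\ref{p:response} now applies. We use it with $x=\sigma_t$ for $t\in[0,L]$, and let the mesh of the partition tend to $0$ after $n\to\infty$. By \eqref{e:fdt}, the increments $\la\sigma_t,B_{s_{j+1}}-B_{s_j}\ra/\sqrt2$ become the measure $\d_sC(t-s)$ on $[a,t]$. This measure is positive, has mass at most $1$, and gives a vanishing mass to $[a,-L]$ as $L\to\infty$. Also, $\la\Pi\sigma_t,\sigma_s\ra\approx q$. We write
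$$
u_t=(1-\Pi)\sigma_t,\qquad\ov C=C-q,\qquad M=\xi'(C)-\xi'(q).
$$

We begin with the energy. We obtain
$$
N^{-1}G(\sigma_t)\approx\beta\int_q^1(\xi'(c)-\xi'(q))\,\d c=\beta\xi_q(1-q).
$$
Since $\nabla H(\Pi\sigma_t)\approx\nabla H(m)\in\mcl V$, the linear term in \eqref{e:G} is negligible, and \eqref{e:hm} follows.

Next, we take $e=u_0$ and a fixed $t\ge0$. We have $\la u_0,\sigma_s\ra\approx\ov C(|s|)$, so that
\begin{align*}
\la\nabla H(\sigma_t),u_0\ra\approx\la\nabla G(\sigma_t),u_0\ra
&\approx\beta\int_{-\infty}^t\ov C(|s|)\,\d_sM(t-s)+\beta\int_{-\infty}^0M(t-s)\,\d_s\ov C(-s)\\
&=\beta M(0)\ov C(t)-\beta\int_0^tM(t-s)\,\d C(s),
\end{align*}
after an integration by parts. Testing \eqref{e:sde} against $u_0$, we arrive at an equation of the type found in \cite{CHS}:
\begin{equation}
\label{e:mct}
C'(t)=-\big(z-\beta^2M(0)\big)\ov C(t)-\beta^2\int_0^tM(t-s)\,\d C(s).
\end{equation}
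At $t=0+$, it reads
\begin{equation}
\label{e:z}
\big(z-\beta^2M(0)\big)(1-q)=1,
\end{equation}
whence $1-q\ge1/z$. Since $C$ and $M$ are non-increasing, \eqref{e:mct} also gives
$$
\beta^2M(t)(1-C(t))\le\ov C(t)/(1-q).
$$
The function $C$ takes every value in $(q,1]$. Dividing by $\ov C(t)$ and letting $C(t)$ decrease to $q$, we get $\chi^2\xi''(q)\le1$.

Finally, let $e$ be a unit vector in the direction of
$$
\beta\nabla H(m)-\big(z-\beta^2M(0)+\beta^2\xi''(q)(1-q)\big)m\in\mcl V .
$$
By \eqref{e:center}, Proposition~\ref{p:response} yields $\la\nabla G(\sigma_t),e\ra\approx\beta(M(0)-\xi''(q)(1-q))\la m,e\ra$. By \eqref{e:G},
$$
\la\nabla H(\sigma_t),e\ra=\la\nabla H(\Pi\sigma_t),e\ra+\la u_t,\nabla^2H(\Pi\sigma_t)e\ra+\la\nabla G(\sigma_t),e\ra .
$$
The middle term is $\approx\la\sigma_t-m,\nabla^2H(m)e\ra\approx0$. Thus $\la\beta\nabla H(\sigma_t)-z\sigma_t,e\ra$ is asymptotically the norm of the vector defining $e$. By \eqref{e:sde}, its average over $[0,L]$ is $\approx L^{-1}\la\sigma_L-\sigma_0,e\ra\approx0$. In view of \eqref{e:z}, this is \eqref{e:tap}.
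\end{proof}

\section{Relaxation at high temperature}
\label{s:high}

In this section, $\zeta$ is a mixture such that
\begin{equation}
\label{e:high}
\zeta''(x)(1-x)^2<1\qquad\text{for all }x\in(0,1].
\end{equation}
Equality is allowed at $x=0$, and we will need this case. Let $\widetilde H$ be a field with covariance $N\zeta(\la\cdot,\cdot\ra)$ on the unit sphere of a subspace of bounded codimension; the codimension plays no role. Let $\mcl Z$ be the average of $e^{\widetilde H}$ over this sphere. Let $(\omega_t)$ be the Langevin dynamics at inverse temperature $1$, started from the Gibbs measure.

The \emph{planted law} $\P^*$ has density $\mcl Z/\E\mcl Z$ with respect to $\P$. Under $\P^*$, the point $\omega_0$ is uniform. Given $\omega_0$, every variable $X$ that is jointly Gaussian with $\widetilde H$ has its mean shifted by the covariance of $X$ and $\widetilde H(\omega_0)$.

\begin{prop}
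\label{p:high}
We have $N^{-1}\log\mcl Z\to\zeta(1)/2$ in $L^1$. Events of exponentially small $\P^*$-probability have vanishing $\P$-probability. Moreover,
$$
\lim_{T\to\infty}\limsup_{N\to\infty}\E\Big\|\frac1T\int_0^T\omega_t\,\d t\Big\|^2=0 .
$$
\end{prop}

\begin{proof}
By \eqref{e:high}, the optimizer in \eqref{e:CS} is $\varphi(x)=1-x$. Together with Gaussian concentration, this gives the first claim. The second follows from
$$
\P[\mcl A]\le\P[\mcl Z\le e^{-\eps N}\E\mcl Z]+e^{\eps N}\P^*[\mcl A].
$$

Under $\P^*$, the dynamics is still stationary given $\widetilde H$, and Lemma~\ref{l:euler} applies. Hence Proposition~\ref{p:local} holds along a subsequence of any sequence of values of $N$, with no entropy production. Call $\widetilde C$ the resulting function. Given $\omega_0$, the field has mean $N\zeta(\la\cdot,\omega_0\ra)$. It follows that $z=1+\zeta'(1)$, and Proposition~\ref{p:response} with $\mcl V=\{0\}$ gives
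$$
\la\nabla\widetilde H(\omega_t),\omega_0\ra\to\zeta'(\widetilde C(t))+\int_0^t\widetilde C(s)\,\d_s\zeta'(\widetilde C(t-s)).
$$
Testing the equation of motion against $\omega_0$, we get
$$
\widetilde C'(t)=-\widetilde C(t)-\int_0^t\zeta'(\widetilde C(t-s))\,\d\widetilde C(s).
$$
The limit $c$ of $\widetilde C$ at infinity therefore solves $c=\zeta'(c)(1-c)$. Integrating \eqref{e:high} shows that $\zeta'(c)(1-c)<c$ for $c\in(0,1]$, so $c=0$. By Lemma~\ref{l:euler}, the overlaps $\la\omega_t,\omega_s\ra$ are exponentially concentrated under $\P^*$. They thus have the same limits under $\P$, and the last claim follows.
\end{proof}

\section{Counting the states}
\label{s:count}

We return to the setting of Section~\ref{s:tap}. Let $y\in(0,\beta)$, and set $r=\chi/y$ and $Q=q+r$, so that
$$
y(Q-q)=\beta(1-q)=\chi .
$$
Since \eqref{e:tap} depends on the temperature only through $\chi$, the point $m$ also solves the TAP equation at inverse temperature $y$ on the sphere $\sqrt QS_N$.

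\begin{thm}
\label{t:count}
Assume that $Q<Q_0$ and that $y(Q-x)<\psi(x)$ for all $x\in(q,Q]$. Then
$$
f\le\big[\beta\msf h+\Theta(\beta,1,q)\big]+\big[F(y,Q)-y\msf h-\Theta(y,Q,q)\big].
$$
\end{thm}

The first bracket is the free energy of one state, and the second bounds the entropy of the set of states.

We first construct the hot cloud. Since $\nabla H(m)\in\mcl V$, we have $H(m+u)=H(m)+G(m+u)$ for $u\in\mcl V^\perp$. By Lemma~\ref{l:fresh}, the field $\widetilde H(\omega)=yG(m+\sqrt r\omega)$ on the unit sphere of $\mcl V^\perp$ has mixture $\zeta(x)=y^2\xi_q(rx)$. As $\zeta''(x)=\chi^2\xi''(q+rx)$, the assumption of the theorem is exactly \eqref{e:high}. Let $(\omega_t)$ be as in Section~\ref{s:high}, built with new randomness.

The point $m+\sqrt r\omega_0$ lies on $\sqrt QS_N$, but its law is singular. We therefore pick $v$ uniformly in $\{v\in\mcl V:\|v-m\|\le1/N\}$, and set
$$
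w=v+(Q-\|v\|^2)^{1/2}\,\omega_0 .
$$
The points $w$ and $\sigma_0$ are independent given $\mcl F_a$. Let $\mcl I$ be their mutual information given $H$.

\begin{lem}
\label{l:info}
As $N\to\infty$, we have $N^{-1}\mcl I\le F(y,Q)-y\,\E h(m)-\Theta(y,Q,q)+o(1)$.
\end{lem}

\begin{proof}
Let $\nu$ be the law of $w$ given $\mcl F_a$, and let $\pi$ be the Gibbs measure at inverse temperature $y$ on $\sqrt QS_N$. Since $\pi$ depends only on $H$, the data processing inequality gives $\mcl I\le\E\,\KL(\nu|\pi)$. Under the uniform measure on $\sqrt QS_N$, the component $v$ along $\mcl V$ has density proportional to $(1-\|v\|^2/Q)^{(N-\dim\mcl V-2)/2}$, with a normalization polynomial in $N$. The direction of the other component is uniform and independent of $v$. Since $yH(w)=yH(m)+\widetilde H(\omega_0)+O(1)$, we find
$$
\KL(\nu|\pi)=\log\int e^{yH(\sqrt Qx)}\d\un(x)-\frac N2\log\frac rQ-yH(m)-\log\mcl Z+O(\log N).
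$$
We conclude by Proposition~\ref{p:high}.
\end{proof}

The next proposition is the only place in this section where the TAP equation is used.

\begin{prop}
\label{p:decode}
We have $m\approx\E[m\,|\,H,w]$.
\end{prop}

\begin{proof}
Let $Y_t=m+\sqrt r\omega_t$ and $\widetilde z=1+\chi y(\xi'(Q)-\xi'(q))$. Under the planted law, $G$ is shifted by $y$ times its covariance with $G(Y_0)$. Differentiating \eqref{e:covG}, we see that
$$
1+\la\omega_0,\nabla\widetilde H(\omega_0)\ra\approx\widetilde z,\qquad\Pi\nabla G(Y_0)\approx y\big(\xi'(Q)-\xi'(q)-\xi''(q)r\big)m,
$$
with exponentially unlikely deviations. By Proposition~\ref{p:high} and stationarity, the same holds under $\P$ at every time $t$. Given $\mcl V$ and $H-G$, the point $\omega_t$ is uniform, while the space $\nabla^2H(m)\mcl V$ is fixed. Hence $\Pi\nabla^2H(m)\omega_t\approx0$. Combining these facts with \eqref{e:G} and \eqref{e:tap}, we obtain
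$$
\chi\Pi\nabla H(Y_t)\approx\big(1+\chi^2\xi''(q)+\chi y(\xi'(Q)-\xi'(q))-\chi^2\xi''(q)\big)m=\widetilde z\,m .
$$
In other words, no force is needed to keep $Y$ in the affine space $m+\mcl V^\perp$. Moreover, $\sqrt r\,\nabla\widetilde H(\omega_t)=\chi(1-\Pi)\nabla H(Y_t)$. On any fixed interval $[0,T]$, the process $Y$ thus solves the integral form of
\begin{equation}
\label{e:decoder}
\d X_t=\big(\chi\nabla H(\hat X_t)-\widetilde zX_t\big)\d t+\sqrt{2r}\,\d B'_t,\qquad X_0=w,
\end{equation}
up to an error $\approx0$. Here $B'$ is the Brownian motion driving $\omega$, completed to a Brownian motion in $\R^N$ that is independent of $(\mcl F_a,w)$. By Gronwall's lemma, the exact solution satisfies $X_t\approx Y_t$ for $t\le T$.

Equation \eqref{e:decoder} involves neither $m$ nor $\mcl V$. Hence $T^{-1}\int_0^TX_t\,\d t$ is a function of $(H,w,B')$. By Proposition~\ref{p:high}, it is arbitrarily close to $m$ when $T$ is large. Since $B'$ is independent of $(H,w,m)$, the result follows.
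\end{proof}

\begin{lem}
\label{l:band}
Let $\rho^w$ be the law of $\sigma_0$ given $(H,w)$. Up to an error $\approx0$,
$$
\beta\,\E h(\sigma_0)-N^{-1}\E\,\KL(\rho^w|\un)\le\beta\msf h+\Theta(\beta,1,q).
$$
\end{lem}

\begin{proof}
Fix $k$. For $x^1,\dots,x^k\in S_N$, let $\ov x$ be their average and $\Gamma$ their Gram matrix. The variance of $\sum_i(H(x^i)-H(\ov x))$ is $NV(\Gamma)$, for a continuous function $V$. Let $\Gamma_q$ be the matrix with diagonal entries $1$ and off-diagonal entries $q$. By convexity of $\xi$ on $[0,1]$,
$$
V(\Gamma_q)=k\xi(1)+k(k-1)\xi(q)-k^2\xi\Big(q+\frac{1-q}k\Big)\le k\,\xi_q(1-q),
$$
and $0<\det\Gamma_q\le k(1-q)^{k-1}$. Define
$$
\phi=\beta\sum_i\big(H(x^i)-H(\ov x)\big)-\frac N2\Big(\beta^2V(\Gamma)+\log\max(\det\Gamma,\det\Gamma_q)\Big).
$$
Under $\un^{\otimes k}$, the off-diagonal entries of $\Gamma$ have density $N^{O(1)}(\det\Gamma)^{(N-k-1)/2}$. Hence $\E\int e^\phi\,\d\un^{\otimes k}\le N^{O(1)}$. Let $\sigma^1,\dots,\sigma^k$ be independent samples from $\rho^w$. The entropy inequality and Jensen's inequality give
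\begin{equation}
\label{e:DV}
\E\,\phi(\sigma^1,\dots,\sigma^k)\le k\,\E\,\KL(\rho^w|\un)+O(\log N).
\end{equation}

We sample each $\sigma^i$ together with its own history up to time $a$, and call $m^i$ the corresponding centre. By Proposition~\ref{p:decode}, $m^i\approx m^j$. Given $H$ and its history, $\sigma^i$ is independent of $w$ and of the other samples. Hence \eqref{e:center} gives, for $i\ne j$,
$$
\la\sigma^i,\sigma^j\ra\approx\la m^i,\sigma^j\ra\approx\la m^i,m^j\ra\approx q .
$$
Thus $\Gamma\approx\Gamma_q$ and $\|\ov\sigma-m^1\|^2\approx(1-q)/k$. In particular, $h(\ov\sigma)$ is asymptotically within $K/\sqrt k$ of $\msf h$. We divide \eqref{e:DV} by $Nk$, take limits, and finally let $k$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:count}]
By the chain rule, $\E[\log\rho_0(\sigma_0)]=\E\,\KL(\rho^w|\un)-\mcl I$. It suffices to add the bounds of Lemmas~\ref{l:info} and~\ref{l:band}.
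\end{proof}

\section{Convergence of the free energy}
\label{s:free}
From now on, time is again counted from the start of the cooling. We write $\pi_\beta$ for the Gibbs measure on $S_N$.

\begin{thm}
\label{t:free}
Assume \eqref{e:frsb}. For every $\ov\beta<\infty$ and $\eps>0$, there exists $\eta>0$ such that for every $\eta$-slow schedule and every $t\ge0$,
$$
\limsup_{N\to\infty}\frac1N\,\E\,\KL\big(\rho_t\,\un\,\big|\,\pi_{\beta(t)}\big)\le\eps,\qquad\limsup_{N\to\infty}\int_0^tI_N\le\eps,
$$
and, if $\beta(t)\ge\eps$,
$$
\limsup_{N\to\infty}\E\big|h(\sigma_t)-\msf E(\beta(t))\big|\le\eps .
$$
\end{thm}

\begin{rem}
Take $\ov\beta$ large and $\beta(t)=\eta t\wedge\ov\beta$. At time $\ov\beta/\eta$, which does not depend on $N$, the energy $h(\sigma_t)$ is as close as we wish to $\max_{S_N}h$. By Lemma~\ref{l:euler}, the probability of failure is exponentially small.
\end{rem}

We first prove the linear bound announced in the introduction.

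\begin{prop}
\label{p:linear}
For every quiet sequence, $\msf E(\beta)-E\le K(F(\beta)-f)$. If $f=F(\beta)$ and $E=\msf E(\beta)$, then $q=q_\beta$.
\end{prop}

\begin{proof}
Recall that $f\le F(\beta)$, and that $q\ge q_\beta$ by Theorem~\ref{t:tap}. If $q=0$, then $q_\beta=0$ and $E=\beta\xi(1)=\msf E(\beta)$. We thus assume $q>0$. Then \eqref{e:tap} and $\|\nabla H(m)\|\le K\|m\|$ force $\beta\ge\chi\ge1/K$.

Let $K_1=2\psi(0)^2/\psi(1)^3$. Since $1-q\ge1/K$, we can fix $c>0$, depending only on $\xi$ and $\ov\beta$, such that
$$
(1-c)^{-1}<Q_0,\qquad c\ov\beta\le\psi(Q_0)/2,\qquad q\,e^{K_1c\ov\beta}\le1-c .
$$
For $y\in[(1-c)\beta,\beta]$, let $\ell_y(x)=\chi+y(q-x)$. This function vanishes at $Q_y=q+\chi/y<Q_0$. The function $\psi-\ell_y$ is concave on $[0,1]$ and non-negative at $q$, and $\ell_y(1)\le c\ov\beta\le\psi(Q_0)/2$. As $\psi$ is non-increasing, we get $\ell_y<\psi$ on $(q,Q_y]$, and $\psi\wedge\ell_y$ is concave on $[0,Q_y]$. Both Theorem~\ref{t:count} and \eqref{e:Fq} therefore apply. Set
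$$
A(y)=\int_0^q\frac{(\psi-\ell_y)_+}{\psi^2},\qquad J(y)=y\int_0^q\frac{(\psi-\ell_y)_+^2}{2\ell_y\psi^2}.
$$
By \eqref{e:hm}, $\msf E(\beta)-E=\msf g(q)-\msf h-A(\beta)$. Theorem~\ref{t:count} and \eqref{e:Fq} then give
\begin{equation}
\label{e:key}
F(\beta)-f\ge(\beta-y)\big(\msf E(\beta)-E+A(\beta)\big)+J(\beta)-J(y).
\end{equation}

Using $y\,\partial_y\ell_y=\ell_y-\chi$, and then $\ell_y\le\beta$, we compute
$$
J'(y)=-A(y)+\chi\int_0^q\frac{(\psi-\ell_y)_+(\psi+\ell_y)}{2\ell_y^2\psi^2}\ge-A(y)+\frac\chi\beta A(y)=-qA(y).
$$
Let $[x_y,q]$ be the part of $[0,q]$ where $\psi\ge\ell_y$. By concavity, $\psi(x)-\ell_y(x)\ge(x-x_y)\psi(1)/2$ on this interval. Hence
$$
A(y)\ge\frac{\psi(1)}{4\psi(0)^2}(q-x_y)^2,\qquad-A'(y)=\int_{x_y}^q\frac{q-x}{\psi(x)^2}\,\d x\le K_1A(y).
$$
It follows that $qA(y)\le(1-c)A(\beta)$ on the whole range of $y$. Choosing $y=(1-c)\beta$ in \eqref{e:key}, we obtain
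$$
F(\beta)-f\ge c\beta\big(\msf E(\beta)-E+cA(\beta)\big).
$$
This proves the first claim. It also proves the second, since $x_\beta=q_\beta$ and $A(\beta)=0$ forces $q=x_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:free}]
Fix a schedule. By \eqref{e:second} and \eqref{e:ibp1}, the functions $E_N$ are asymptotically equicontinuous. From any sequence of values of $N$, we can thus extract one along which $E_N$ converges locally uniformly to some $E(\cdot)$, and $I_N\,\d t$ converges vaguely to some measure $\lambda$. Let
$$
W(t)=\int_0^t\big(\msf E(\beta(s))-E(s)\big)\,\d\beta(s).
$$
By \eqref{e:second}, both $F(\beta(t))-f_N(t)$ and $\int_0^tI_N$ are at most $W(t)+o(1)$. In particular, $0\le W\le K$ and $\lambda(\R_+)\le K$.

Let $\eps'>0$. There exist $L$ and $\delta>0$ with the following property. For every $\delta$-slow schedule, every subsequence as above, and every $t$ such that $\beta(t)\ge\eps'$ and $\lambda([t-L,t+L])\le\delta$, we have
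$$
\msf E(\beta(t))-E(t)\le KW(t)+\eps'.
$$
Indeed, counterexamples with $L=n$ and $\delta=1/n$ would contain a quiet sequence contradicting Proposition~\ref{p:linear}.

The set of $t$ with $\lambda([t-L,t+L])>\delta$ has Lebesgue measure at most $2LK/\delta$. If the schedule is $\eta$-slow, its measure under $\d\beta$ is at most $2\eta LK/\delta$. The set where $\beta(t)<\eps'$ has measure at most $\eps'$ under $\d\beta$. For $\eta$ small enough, we get
$$
W(t)\le K\int_0^tW(s)\,\d\beta(s)+K\eps'\qquad\text{for all }t\ge0 .
$$
By Gronwall's lemma, $W\le K\eps'e^{K\ov\beta}$. This proves the first two bounds.

We turn to the energy. Let $\mcl P$ be a set of degrees, and $H_{\mcl P}$, $\xi_{\mcl P}$ the corresponding parts of $H$ and $\xi$. For $\theta\in(0,1)$, we apply the Gibbs variational principle to the measure $\rho_t\,\un$ and the Hamiltonian $H\pm\theta H_{\mcl P}$. We bound the free energy of the latter by taking $\varphi=\varphi_\beta$ in \eqref{e:CS}, where $\beta=\beta(t)$. This gives
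\begin{equation}
\label{e:parts}
\Big|N^{-1}\E H_{\mcl P}(\sigma_t)-\int_0^1\xi_{\mcl P}''\,\varphi_\beta\Big|\le\frac{F(\beta)-f_N(t)}{\beta\theta}+K\theta+o(1).
\end{equation}
We take for $\mcl P$ the set of all degrees, and conclude by Lemma~\ref{l:euler}.
\end{proof}

We can now identify the plateau of the correlation function. Let
$$
m_{t,L}=\frac1L\int_t^{t+L}\sigma_s\,\d s .
$$

\begin{prop}
\label{p:plateau}
For every $\eps>0$ and every $L$ large enough, there exists $\eta>0$ such that the following holds. For every $\eta$-slow schedule and every $t$ with $\beta(t)\ge\eps$, writing $q=q_{\beta(t)}$,
$$
\limsup_{N\to\infty}\E\Big[\big|\la\sigma_{t+L},\sigma_t\ra-q\big|+\big|\|m_{t,L}\|^2-q\big|+\big|h(m_{t,L})-\msf g(q)\big|\Big]\le\eps .
$$
\end{prop}

\begin{proof}
By Theorem~\ref{t:free}, every sequence with $\eta_n\to0$ and $\beta_n(t_n)\to\beta\ge\eps$ is quiet, and satisfies $f=F(\beta)$ and $E=\msf E(\beta)$. By Proposition~\ref{p:linear} and \eqref{e:hm}, we have $q=q_\beta$ and $\msf h=\msf g(q_\beta)$. The possible limits $(\beta,C)$ form a compact set, by a diagonal argument. By Dini's theorem, $C(u)$ decreases to $q_\beta$ uniformly over this set. This handles the first two terms. For fixed $L$, the squared distance between $m_{t,L}$ and a much longer time average converges to $L^{-2}\int_0^L\!\int_0^LC(|u-v|)\,\d u\,\d v-q_\beta$. This is uniformly small for $L$ large, and $h$ is Lipschitz, so \eqref{e:hm} handles the third term.
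\end{proof}

\section{Convergence of the response}
\label{s:response}

Let $C_N(t,s)=\E\la\sigma_t,\sigma_s\ra$ be the correlation function. Let $R_N(t,s)=\beta(s)r_N(t,s)$, with $r_N$ as in \eqref{e:r}. This is the mean linear response of a spin at time $t$ to a magnetic field applied to it at time $s$.

\begin{thm}
\label{t:response}
Assume \eqref{e:frsb}, and let $p$ be such that $\gamma_p\ne0$. For every $\eps>0$, there exists $\eta>0$ such that for every $\eta$-slow schedule and every $t$ with $\beta=\beta(t)\ge\eps$,
$$
\limsup_{N\to\infty}\Big|\int_0^tC_N(t,s)^{p-1}R_N(t,s)\,\d s-\beta\int_0^1x^{p-1}\mu_\beta([0,x])\,\d x\Big|\le\eps .
$$
\end{thm}

\begin{rem}
The fluctuation-dissipation theorem $R=\beta\,\partial_sC$ would give $1$ in place of $\mu_\beta([0,x])$. Theorem~\ref{t:response} is the relation $R=\beta\mu_\beta([0,C])\,\partial_sC$, tested against $C^{p-1}$. In \cite[(2.3)--(2.4)]{CK}, the dynamical order parameter is defined through these same integrals, and \cite[(7.8)]{CK} is the prediction that it equals the Parisi measure. If all the $\gamma_p$ are non-zero, as for $\xi''(q)=2+e^q$, then the theorem covers every polynomial test function vanishing at $0$.
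\end{rem}

\begin{proof}
We apply Proposition~\ref{p:response} on $[0,t]$, with $\mcl V=\{0\}$ and $x=\sigma_t$, to the component of degree $p$. For fixed $t$, the function $r_N$ is bounded and $C_N$ is equicontinuous. By Lemma~\ref{l:euler} and \eqref{e:r}, we obtain
$$
N^{-1}\E H_p(\sigma_t)=p\gamma_p^2\int_0^tC_N(t,s)^{p-1}R_N(t,s)\,\d s+o(1).
$$
By \eqref{e:parts} and Theorem~\ref{t:free}, the left-hand side is close to
$$
p(p-1)\gamma_p^2\int_0^1x^{p-2}\varphi_\beta(x)\,\d x=p\gamma_p^2\,\beta\int_0^1x^{p-1}\mu_\beta([0,x])\,\d x .\qedhere
$$
\end{proof}

\section{Ultrametricity}
\label{s:ultra}

\begin{thm}
\label{t:ultra}
Assume \eqref{e:frsb}, and that $\xi$ is even and not purely quadratic. For every $\eps>0$ and every $L$ large enough, there exists $\eta>0$ such that the following holds. Consider an $\eta$-slow schedule and times $t_1,t_2,t_3$, in any order, with $\beta(t_i)\ge\psi(0)$. Let $m^i=m_{t_i,L}$. With probability tending to $1$ as $N\to\infty$,
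$$
|\la m^1,m^3\ra|\ge|\la m^1,m^2\ra|\wedge|\la m^2,m^3\ra|-\eps .
$$
\end{thm}

The idea is to follow the conditional expectations of the $m^i$ as the noise is revealed. To end with an optimal energy, each of them must always move along the top eigenvectors of the Hessian. At two distinct points, these directions are nearly orthogonal, so the paths form a tree.

For $v=(v^1,v^2)$ and $\delta=(\delta^1,\delta^2)$, let $M_{ij}=\xi''(\la v^i,v^j\ra)>0$, let $\kappa(v)=M_{12}/\sqrt{M_{11}M_{22}}$, and set
$$
X(v,\delta)=\frac12\sum_i\la\delta^i,\nabla^2H(v^i)\delta^i\ra,
$$
$$
\Xi(v,\delta)=\sum_i\sqrt{M_{ii}}\,\|\delta^i\|^2-\frac{(1-\kappa(v))^2\la\delta^1,\delta^2\ra^2}{2\psi(0)(\|\delta^1\|^2+\|\delta^2\|^2)}.
$$

\begin{lem}
\label{l:hessian}
For every $\eps>0$, there exists $k$ such that the following holds with probability tending to $1$. Let $\|v^1\|,\|v^2\|\le1$. Let $\delta_1,\dots,\delta_k$ be pairs of vectors of norm at most $2$, orthogonal to $v^1$ and $v^2$, and such that vectors from distinct pairs are orthogonal. Then
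$$
\frac1k\sum_{l=1}^k\big(X(v,\delta_l)-\Xi(v,\delta_l)\big)\le\eps .
$$
\end{lem}

\begin{proof}
Fix $v$, and let $\delta$ range over the pairs orthogonal to $v^1,v^2$ with a given Gram matrix $\Gamma$. The process $X(v,\cdot)$ has covariance $(2N)^{-1}\sum M_{ij}\la\delta^i,\widetilde\delta^j\ra^2$. Let $(g^1,g^2)$ have independent Gaussian coordinates, with variances $\Gamma_{11},\Gamma_{22}$ and covariance $\kappa\Gamma_{12}$, and set $Y(\delta)=\sum_i\sqrt{M_{ii}}\la g^i,\delta^i\ra$. Since $M_{ij}>0$ and $\Gamma_{ij}^2-x^2\le2\Gamma_{ij}(\Gamma_{ij}-x)$, the Sudakov--Fernique inequality gives $\E\sup X\le\E\sup Y$. Up to $o(1)$, we have
$$
Y(\delta)=\sum_i\sqrt{M_{ii}}\Big(\Gamma_{ii}-\frac12\|g^i-\delta^i\|^2\Big)
$$
and
$$
(1-\kappa)^2\Gamma_{12}^2=\big(\la g^1,g^2\ra-\la\delta^1,\delta^2\ra\big)^2\le(\Gamma_{11}+\Gamma_{22})\sum_i\|g^i-\delta^i\|^2 .
$$
Hence $\E\sup X\le\Xi+o(1)$.

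For mutually orthogonal pairs, $\sum_lX(v,\delta_l)$ has variance at most $Kk/N$. By Gaussian concentration, for fixed $v$ and fixed Gram matrices, the bound holds with $\eps/2$ outside an event of probability $e^{-k\eps^2N/K}$. We take a union bound over a finite net of Gram matrices and over a net of $v$. For the latter, we describe $v$ by an orthonormal $2$-frame and by its coordinates in this frame. The net has cardinality $e^{K(\eps)N}$, independently of $k$. Nearby frames are exchanged by a rotation close to the identity, which we also apply to the $\delta_l$. We conclude by \eqref{e:reg}, taking $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ultra}]
We extend $B$ to $[-1,0]$, realize the initial configuration as the direction of $B_0-B_{-1}$, and extend the filtration accordingly, with $\mcl F_{-1}=\sigma(H)$. Let $v^i_s=\E[m^i|\mcl F_s]$. Since $H$ is even, $v^i_{-1}=0$. By the Clark--Ocone formula and the gradient bound, $v^i$ is a stochastic integral of matrices whose operator norms have a fourth moment bounded in $N$. This bound depends on the $t_i$ and on $L$.

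Take a grid $(s_j)$ of mesh $\tau$ from $-1$ to $\max t_i+L$. Write $v_j^i$ for $v^i_{s_j}$ and $\delta^i_j=v^i_{j+1}-v^i_j$. Then $\E\|\delta_j^i\|^4=O(\tau^2)$, and $\la\delta^i_j,e\ra\to0$ as $N\to\infty$ for every bounded $\mcl F_{s_j}$-measurable $e$. Likewise, conditionally independent copies of $\delta_j=(\delta_j^1,\delta_j^2)$ are asymptotically orthogonal. After an $o(1)$ correction, Lemma~\ref{l:hessian} applies to $k$ such copies. We deduce that $\E X(v_j,\delta_j)\le\E\,\Xi(v_j,\delta_j)+o(1)$.

We expand $h(v^i_{j+1})-h(v^i_j)$ to second order and sum over $j$. The first-order terms have mean zero, and the remainders add up to $O(\sqrt\tau)$. Moreover, $\|v_{j+1}^i\|^2=\|v_j^i\|^2+\|\delta_j^i\|^2+o(1)$, so that
$$
\sum_j\xi''(\|v^i_j\|^2)^{1/2}\|\delta_j^i\|^2\le\msf g(\|m^i\|^2)+o(1).
$$
We obtain
$$
\E\sum_j\frac{(1-\kappa(v_j))^2\la\delta_j^1,\delta_j^2\ra^2}{2\psi(0)(\|\delta_j^1\|^2+\|\delta_j^2\|^2)}\le\sum_{i=1}^2\E\big[\msf g(\|m^i\|^2)-h(m^i)\big]+O(\sqrt\tau)+o(1).
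$$
By Proposition~\ref{p:plateau}, the right-hand side is as small as we wish if we choose $L$ large, then $\eta$ small, and then $\tau$ small. By the Cauchy--Schwarz inequality, the same is true of
\begin{equation}
\label{e:tree}
\E\sum_j(1-\kappa(v_j))\,|\la\delta_j^1,\delta_j^2\ra| .
\end{equation}

The series $\xi''$ has a constant term and a non-constant one. The case of equality in the Cauchy--Schwarz inequality thus shows that $\kappa(v)=1$ only if $v^1=\pm v^2$. By compactness, $1-\kappa(v)$ is bounded below when $d(v):=\min_\pm\|v^1\pm v^2\|$ exceeds a given $\alpha>0$. Up to $o(1)$, the sequence $d(v_j)$ is non-decreasing, and the increments of $\la v_j^1,v_j^2\ra$ are the $\la\delta_j^1,\delta_j^2\ra$. Let $j_{12}$ be the last index with $d(v_j)\le\alpha$. By \eqref{e:tree}, the overlap is nearly constant after $j_{12}$. Hence, with probability close to $1$, we have for all $j$
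$$
|\la v_j^1,v_j^2\ra|=\|v^1_{j\wedge j_{12}}\|^2+O(\alpha)=\|v^2_{j\wedge j_{12}}\|^2+O(\alpha).
$$
The same holds for the two other pairs. In particular, $|\la v_j^1,v_j^3\ra|$ is non-decreasing up to $O(\alpha)$. At the index $j=j_{12}\wedge j_{23}$, the three vectors agree up to sign and up to $O(\alpha)$. Therefore
$$
|\la m^1,m^3\ra|\ge\|v^2_{j_{12}\wedge j_{23}}\|^2-O(\alpha)\ge|\la m^1,m^2\ra|\wedge|\la m^2,m^3\ra|-O(\alpha).
$$
The overlaps are concentrated by Lemma~\ref{l:euler}, so this holds with probability tending to $1$. It remains to choose $\alpha$ small.
\end{proof}

\end{document}
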